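\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[The conical touch between free and fixed boundaries]{On the conical touch between the free and the fixed boundaries for the one- and two-phase obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of
$$
\Delta u=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}},\qquad \lambda_\pm>0,
$$
near a point of the fixed boundary where $u$ and $\nabla u$ vanish. We prove that the blow-up is unique, in every dimension and for arbitrary $C^{2,Dini}$ boundary data. When the Hessian of the data is semidefinite, as it always is in the classical obstacle problem, we find all blow-ups. They are quadratic polynomials, or explicit solutions whose free boundary is a quadric cone.
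\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Problem}

The two-phase obstacle problem
\begin{equation}\label{main}
\Delta u=\beta(u):=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}},\qquad\lambda_\pm>0,
\end{equation}
goes back to G. S. Weiss \cite{W2}. Its interior theory was developed by N. N. Uraltseva \cite{U} and by H. Shahgholian, N. N. Uraltseva and G. S. Weiss \cite{SUW}. Its weak solutions are the minimizers of
$$
J(u)=\int|\nabla u|^2+2\lambda_+u^++2\lambda_-u^-\,dx .
$$
The non-negative ones are exactly the solutions of the classical obstacle problem (see \cite{C}, \cite{PSU}).

We ask in which shape the free boundary arrives at the fixed one. Let $u\in W^{1,2}(B_1^+)$, $n\ge2$, solve (\ref{main}), and let its trace $f$ on $\Pi=\{x_1=0\}$ be of class $C^2$. At a touch point where $\nabla u\ne0$ the implicit function theorem gives the answer. So we assume
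\begin{equation}\label{cond}
u(0)=|\nabla u(0)|=0,\qquad |D^2f(x')-D^2f(0)|\le\omega(|x'|),
\end{equation}
where $\omega$ is non-decreasing and $\int_0^1\omega(s)s^{-1}ds<\infty$. We always choose the coordinates in $\Pi$ so that
$$
q(x'):=\tfrac12\,x'\cdot D^2f(0)x'=\sum_{j=2}^na_jx_j^2 .
$$

If $q=0$, the touch is tangential. This was shown by Shahgholian and Uraltseva \cite{SU} for one phase and $f\equiv0$, and by J. Andersson, N. Matevosyan and H. Mikayelyan \cite{AMM} for (\ref{main}). See \cite{I}, \cite{HH} for nonlinear operators. An example in \cite{AMM} shows that the hypothesis on the data is needed. Non-tangential touch was studied in \cite{AS}, \cite{A} and \cite{AM} under structural conditions on the data, with the touch described by an angle. The model there is $f=a(x_2^+)^2$, which is only $C^{1,1}$ and lies outside our setting. For a general Hessian in dimension $n\ge3$, neither the possible blow-ups nor their uniqueness seem to have been known, even in the classical problem.

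We prove uniqueness of the blow-up for every $q$, and we classify the blow-ups for every semidefinite $q$. For the classical problem this is the boundary counterpart of Caffarelli's description of interior blow-ups \cite{C}, with quadric cones in place of half-spaces. It may also be compared with the theorem of Eberle, Figalli and Weiss \cite{EFW} on entire solutions, where ellipsoids and paraboloids appear.

\subsection{Notations}\

\begin{tabbing}
$\R^n_+$, $B_r^+$, $S^+$ \hspace{8mm} \= $\{x_1>0\}$, \ $B_r\cap\R^n_+$, \ $\partial B_1\cap\R^n_+$,\\
$x'$ \> $(x_2,\dots,x_n)$; the index $j$ runs from $2$ to $n$,\\
$W_j$ \> $\{x_1>0,\ x_j>0\}$,\\
$v^\pm$, $\Omega_v^\pm$ \> $\max(\pm v,0)$, \ $\{x_1>0,\ \pm v>0\}$,\\
$\Gamma_v$ \> $\partial\Omega_v^+\cup\partial\Omega_v^-$ within the open domain of $v$,\\
$v_r(x)$ \> $v(rx)/r^2$,\\
$R_jv$ \> $v$ composed with the reflection $x_j\mapsto-x_j$,\\
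$v^*(x)$ \> $v(x_1,-x')$; we call $v$ \emph{even} if $v=v^*$,\\
$\|v\|_\infty$, $\|v\|_2$ \> the norms of $L^\infty(B_1^+)$ and $L^2(S^+)$,\\
$\|v\|_1$ \> $\int_{S^+}|v|\,x_1$,\\
$L$ \> $\Delta_{S^{n-1}}+2n$,\\
$\HH(q)$ \> the solutions of (\ref{main}) in $\R^n_+$ which are homogeneous\\
\> of degree two and equal to $q$ on $\Pi$.
\end{tabbing}

\subsection{``Typical'' examples}\label{examples}

We adapt the classical formula for the potential of an ellipsoid in confocal coordinates (see \cite{IT} for this circle of ideas). For $\kappa=(\kappa_2,\dots,\kappa_n)\in[0,\infty)^{n-1}$ and $0\le s<1$, put $|\kappa|=\sum\kappa_j$, $A(s)=\prod(1+s\kappa_j)$, $H(s)=(1-s)A(s)$ and
$$
G(x,s)=\sum_j\frac{\kappa_jx_j^2}{1+s\kappa_j}-\frac{x_1^2}{1-s},\qquad
Q_\kappa(x)=G(x,0)=\sum_j\kappa_jx_j^2-x_1^2 .
$$
For $c\ge0$ define
\begin{equation}\label{Ukappa}
U_{\kappa,c}(x)=\frac14\int_0^1\big(G(x,s)+c\big)^+\frac{ds}{\sqrt{H(s)}},\qquad U_\kappa=U_{\kappa,0}.
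\end{equation}
We have $\partial_sG=-\frac14|\nabla G|^2$ and $\Delta G=2H'/H$. Hence $U_{\kappa,c}$ vanishes exactly where $Q_\kappa+c\le0$. At the other points of $\R^n_+$ the function $G(x,\cdot)+c$ has a single zero $\tau(x)\in(0,1)$, at which $\nabla G\cdot\nabla\tau=4$. Therefore
$$
\nabla U_{\kappa,c}=\frac14\int_0^\tau\frac{\nabla G}{\sqrt H}\,ds,\qquad
\Delta U_{\kappa,c}=\frac12\int_0^\tau\frac{H'}{H^{3/2}}\,ds+\frac1{\sqrt{H(\tau)}}=1 .
$$
The gradient vanishes on the quadric $Q_\kappa+c=0$, where $\tau=0$. So $\lambda_+U_{\kappa,c}$ is a non-negative solution of (\ref{main}). For $\kappa\ne0$ its free boundary is a quadric cone if $c=0$, and a sheet of a hyperboloid if $c>0$; both are invariant in the directions with $\kappa_j=0$. On $\Pi$ we have $U_{\kappa,c}=cI_0+\sum\kappa_jI_jx_j^2$, where
$$
I_0(\kappa)=\frac14\int_0^1\frac{ds}{\sqrt H},\qquad
I_j(\kappa)=\frac14\int_0^1\frac{ds}{(1+s\kappa_j)\sqrt H}.
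$$
Using $A(s)\ge1+s\kappa_j$ and integrating, we get
\begin{equation}\label{Ibound}
\kappa_jI_j\le\frac{\kappa_j}{2(1+\kappa_j)},\qquad\text{and so}\qquad 0\le U_\kappa\le\tfrac12|x'|^2 .
\end{equation}
For $|\kappa|<1$ we also obtain a two-phase solution,
\begin{equation}\label{Vkappa}
V_\kappa=(\lambda_++\lambda_-)U_\kappa+\frac{\lambda_-}{2(1-|\kappa|)}\,Q_\kappa .
\end{equation}
Indeed, $V_\kappa$ has the sign of $Q_\kappa$, and $\Delta V_\kappa=(\lambda_++\lambda_-)\chi_{\{Q_\kappa>0\}}-\lambda_-$.

Take for instance $n=3$ and $\kappa_2=\kappa_3=\cot^2\theta$. Then $\lambda_+U_\kappa$ vanishes on a circular cone of half-opening $\theta$, and its trace $f$ satisfies
$$
\Delta f/\lambda_+=\cos^2\theta+\cos\theta\,\sin^2\theta\,\operatorname{artanh}(\cos\theta).
$$
This tends to $0$ as $\theta\to\pi/2$ and to $1$ as $\theta\to0$, but it exceeds $1$ for small $\theta$. Thus touch is possible although $\Delta f>\lambda_+$, and two different cones can carry the same data. These solutions are not convex, since $D_{11}u<0$ on $\Pi\setminus\{0\}$.

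\section{Main results}

The first theorem holds without any assumption on the Hessian of the data. We say that sets $E_r$ converge to $E$ in $\R^n_+$ if each point of $E\cap\R^n_+$ is a limit of points of $E_r$, and each other point of $\R^n_+$ has a neighbourhood which misses $E_r$ for small $r$.

\begin{thmA}
Let $u$ solve (\ref{main}) in $B_1^+$ and satisfy (\ref{cond}). Then the full limit
$$
u_0(x)=\lim_{r\to0}\frac{u(rx)}{r^2}
$$
exists in $C^1_{loc}(\overline{\R^n_+})$, and $u_0\in\HH(q)$. The rescaled phases $r^{-1}\Omega_u^\pm$ converge in $\R^n_+$ to the cones $\overline{\Omega_{u_0}^\pm}$.
\end{thmA}

The second theorem lists the limits for $q\ge0$. For $q\le0$ one applies it to $-u$, with $\lambda_\pm$ interchanged.

\begin{thmB}
Let $q\ge0$. Then $\HH(q)$ consists of those of the following functions whose trace on $\Pi$ is $q$:
\begin{itemize}
\item[(i)] non-negative quadratic forms $P$ with $\Delta P=\lambda_+$;
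\item[(ii)] $\lambda_+U_\kappa$ with $\kappa\in[0,\infty)^{n-1}$;
\item[(iii)] $V_\kappa$ with $\kappa\in[0,\infty)^{n-1}$ and $|\kappa|<1$.
\end{itemize}
Exactly one element is of type (iii).

Write $q=t\lambda_+p$, where $p\ge0$ and $\Delta p=1$. There is $t_*=t_*(p)\in[1,\infty)$ such that the number of even non-negative elements of $\HH(q)$ is two for $t<t_*$, one for $t=t_*$, and zero for $t>t_*$. They are ordered. For $t\le1$ the largest one is $\lambda_+(tp+\frac{1-t}2x_1^2)$; apart from this polynomial they are of type (ii). Finally, $t_*=1$ if $p$ has rank one, and $t_*>1$ otherwise.
\end{thmB}

A polynomial of type (i) requires $t\le1$. So the two theorems give a sharp boundary point lemma.

\begin{cor}
Let $u\ge0$ solve (\ref{main}) in $B_1^+$, with $f\in C^{2,Dini}$ and $f(0)=0$. If $q=t\lambda_+p$ with $t>t_*(p)$, then $D_1u(0)>0$ and $0\notin\overline{\Gamma_u}$. For $0<t\le t_*(p)$ both conclusions can fail.
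\end{cor}

The third theorem describes the free boundary itself. Let $q\ge0$, and let $x'$ be near $0$. We denote by $\pi(x')$ the point obtained from $x'$ by minimizing $f$ near $0$ in the variables with $a_j>0$, keeping the others fixed. By the implicit function theorem $\pi$ is well defined and continuous, and $\pi(0)=0$.

\begin{thmC}
Let $u$ be as in Theorem A, with $q\ge0$. Suppose that $u_0$ is not a polynomial, so that $u_0=\lambda_+U_\kappa$ or $u_0=V_\kappa$ with $\kappa\ne0$. Then $r^{-1}\Gamma_u$ converges in $\R^n_+$ to the cone $\{Q_\kappa=0\}$. Moreover:

{\rm(a)} If $q$ is positive definite, then near the origin $\overline{\Gamma_u}$ is a graph
$$
x_1=\Big(\sum\kappa_jx_j^2\Big)^{1/2}+e(x'),\qquad e\in C^1,\quad e(0)=|\nabla e(0)|=0 .
$$

{\rm(b)} Let $u\ge0$, and let $u_0$ be the smaller of two distinct even non-negative elements of $\HH(q)$; the latter is automatic if $\Delta f(0)\le\lambda_+$. Then near the origin $\Omega_u^+=\{0<x_1<\varphi(x')\}$, where $\varphi\ge0$ is Lipschitz and
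$$
\varphi(x')^2=(1+o(1))\Big(\sum\kappa_j\big(x_j-\pi_j(x')\big)^2+\frac{f(\pi(x'))}{\lambda_+I_0(\kappa)}\Big)\quad\text{as }x'\to0 .
$$
\end{thmC}

\begin{rem}
For indefinite $q$ we have no formula for $u_0$. We do show that the non-polynomial elements of $\HH(q)$ are symmetric and totally ordered (Lemma \ref{order}).
\end{rem}

\begin{rem}
The Dini condition cannot be dropped from Theorem A. Let $z=x_1+ix_2$. For small $\epsilon>0$ the function
$$
\frac{\lambda_+}{2n}|x|^2+\epsilon\operatorname{Im}\big(z^2\sin\log\log(e^2/z)\big)
$$
is a positive solution with $C^2$ data. All the polynomials $\frac{\lambda_+}{2n}|x|^2+2\epsilon bx_1x_2$ with $|b|\le1$ are its blow-ups.
\end{rem}

\begin{rem}
We prove the convergence $u_r\to u_0\in\HH(q)$ for the more general equation
\begin{equation}\label{pert}
\Delta u=\beta(u)+g,\qquad\|g(r\,\cdot)\|_{L^{2n}(B_1^+)}\le\omega(r).
\end{equation}
This covers $C^{2,Dini}$ domains and Dini continuous coefficients $\lambda_\pm(x)$. Indeed, flattening the boundary produces an error $|g|\le C(|x||D^2u|+|\nabla u|+\omega(|x|))$. Since $u\in W^{2,2n}$ and $\nabla u(0)=0$, condition (\ref{pert}) holds with the modulus $C(\sqrt r+\omega(r))$.
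\end{rem}

\section{Technicalities}

\subsection{Non-degeneracy and comparison}

We first collect some standard facts (see \cite{PSU}). Bounded solutions with bounded $C^2$ data satisfy $W^{2,2n}$ estimates locally up to $\Pi$. Hence they are locally precompact in $C^1$, and their limits are solutions. For two solutions $v,w$ of (\ref{main}), Kato's inequality gives
\begin{equation}\label{kato}
\Delta(v-w)^+\ge(\beta(v)-\beta(w))^+\ge0 .
\end{equation}
If $v$ is a solution in $B_\rho(x)$, we have the non-degeneracy estimate
\begin{equation}\label{nondeg}
\sup_{B_\rho(x)}v^\pm\ge\frac{\lambda_\pm}{2n}\rho^2\qquad\text{if }x\in\overline{\Omega_v^\pm}.
\end{equation}
If $h\in C(\overline{B_1^+})$ is non-negative, subharmonic and zero on $\Pi$, then Poisson's formula gives
\begin{equation}\label{poisson}
h\le C\|h\|_1\,x_1\quad\text{in }B_{1/2}^+ .
\end{equation}
We also use the following results of Caffarelli (\cite{C}; see also \cite{PSU}).

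\begin{lemma}\label{caff}
The free boundary of a non-negative solution $v$ has measure zero. Suppose that near an interior point $\Gamma_v$ is a smooth hypersurface with $v=0$ on one side, and that non-negative solutions $v_k$ converge uniformly to $v$. Then, in a fixed smaller neighbourhood, $\Gamma_{v_k}$ has the same property for large $k$, and $\Gamma_{v_k}\to\Gamma_v$ in $C^1$.
\end{lemma}

By a \emph{$q$-solution} we mean a solution $v\in C(\overline{B_1^+})$ of (\ref{main}) with $v=q$ on $\Pi$. If $v$ is a $q$-solution, so are $R_jv$ and $v_r$ for $r\le1$.

\begin{lemma}\label{approx}
Let $u$ satisfy (\ref{pert}) and (\ref{cond}), and let $r\le\frac12$. There is a $q$-solution $v$ with $\|u_r-v\|_\infty\le C\omega(r)$. There is also an even $q$-solution $v$ with $\|u_r-v\|_\infty\le C\omega(r)+\|u_r-u_r^*\|_\infty$.
\end{lemma}

\begin{proof}
Let $v$ minimize $J$ in $B_1^+$ with boundary values $u_r-f_r+q$, or with the even part of these values. In the second case $v$ is even, by uniqueness of the minimizer. We have $|f_r-q|\le\omega(r)$ and $\Delta|u_r-v|\ge-|g(r\,\cdot)|$. The maximum principle gives both estimates.
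\end{proof}

\subsection{Monotonicity formulae}

The first formula measures the asymmetry of a solution. Comparison with a reflection was used at interior points of the planar problem in \cite{SW}. Put
$$
\ell_j(v)=\int_{S^+\cap W_j}|v-R_jv|\,x_1x_j .
$$

\begin{lemma}\label{refl}
Let $v$ be a $q$-solution.

{\rm(a)} We have $\ell_j(v_r)\le\ell_j(v)$ for $r<1$. If equality holds, then $|v-R_jv|$ is harmonic in $W_j\cap B_1$.

{\rm(b)} We have $|v-R_jv|\le C\ell_j(v)$ in $B_{1/2}^+$.

{\rm(c)} If $q$ changes sign and $\|v\|_\infty\le M$, then $\ell_j(v_{1/2})\le\vartheta\,\ell_j(v)$ with $\vartheta=\vartheta(n,\lambda_\pm,q,M)<1$.
\end{lemma}

\begin{proof}
The function $z=|v-R_jv|$ is subharmonic in $W_j\cap B_1$ and vanishes on $\partial W_j$. Let $h\ge z$ be the harmonic function with the same boundary values, extended oddly in $x_1$ and $x_j$. Expanding $h$ in spherical harmonics, we see that $\int_{S^+\cap W_j}h_rx_1x_j$ does not depend on $r$. With $\psi=h-z$ this gives
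\begin{equation}\label{defect}
\ell_j(v)-\ell_j(v_r)=\int_{S^+\cap W_j}\psi_r\,x_1x_j .
\end{equation}
Since $\psi$ is non-negative and superharmonic, (a) follows.

The Poisson kernel of the quarter ball at $(x,\theta)$ is $c_n(1-|x|^2)$ times the second difference of $s^{-n/2}$ at $s=|x-\theta|^2$, with steps $4x_1\theta_1$ and $4x_j\theta_j$. Hence
\begin{equation}\label{quarter}
c\,\ell_j(v)\,x_1x_j\le h\le C\ell_j(v)\,x_1x_j\quad\text{in }W_j\cap B_{1/2},
\end{equation}
which gives (b).

In (c) all constants may depend on $n,\lambda_\pm,q,M$. We have $|\nabla v|\le K$ in $B_{1/2}^+$, and $q$ takes both signs on $\{x_j>0\}$. So there are fixed balls $B_\eta(x^\pm)\Subset W_j\cap B_{1/2}$ on which $\pm v>0$ and $\pm R_jv>0$. Let $T$ be their convex hull. For $|y|<\eta$, let $\Sigma$ be the segment from $x^-+y$ to $x^++y$, and let $m=\min_\Sigma z$.

If $m>0$, then, say, $v\ge R_jv+m$ on $\Sigma$. The last zero of $v$ on $\Sigma$ is then followed by an interval of length $m/K$ on which $v>0>R_jv$. So in any case $m\le C\int_\Sigma|\beta(v)-\beta(R_jv)|$. By (\ref{quarter}),
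$$
c\,\ell_j(v)\le m+\max_\Sigma\psi\le C\int_\Sigma\big(|\beta(v)-\beta(R_jv)|+\psi+|\nabla\psi|\big).
$$
We integrate in $y$ and use $-\Delta\psi\ge|\beta(v)-\beta(R_jv)|$, which follows from (\ref{kato}). This yields
$$
\ell_j(v)\le C\big(|\Delta\psi|(T)+\|\psi\|_{W^{1,1}(T)}\big).
$$
By the interior estimates and the weak Harnack inequality for non-negative superharmonic functions, the right side is at most $C\inf_E\psi$. Here $E$ is a fixed closed cap in $W_j\cap\partial B_{1/2}$. Now (\ref{defect}) gives $\ell_j(v)\le C(\ell_j(v)-\ell_j(v_{1/2}))$.
\end{proof}

The second formula is of the type introduced by Alt, Caffarelli and Friedman \cite{ACF}. For even functions in a half-ball there is a gain over the quadratic scaling, and the proof is elementary.

\begin{lemma}\label{product}
There is $\gamma=\gamma(n)>0$ with the following property. Let $h,k\in C(\overline{B_1^+})$ be even, non-negative, subharmonic, Lipschitz in $B_r^+$ for $r<1$, and zero on $\Pi$. If $hk=0$, then
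$$
\|h_r\|_2\,\|k_r\|_2\le r^{2\gamma}\|h\|_2\,\|k\|_2,\qquad0<r\le1 .
$$
\end{lemma}

\begin{proof}
An even function $\phi\in L^2(S^+)$, extended oddly in $x_1$, satisfies $\phi(-x)=-\phi(x)$. So its expansion $\phi=\sum\phi_m$ in spherical harmonics contains only odd degrees $m$, and $\phi_1$ is a multiple of $x_1$. Put $E(\phi)=\sum m\|\phi_m\|_2^2$. We claim that
\begin{equation}\label{gap}
E(\phi)+E(\psi)\ge4+2\gamma
\end{equation}
for even $\phi,\psi$ with $\|\phi\|_2=\|\psi\|_2=1$ and $\phi\psi=0$.

Bessel's inequality gives $\|\phi_1\|_2^2+\|\psi_1\|_2^2\le1$. Therefore
$$
E(\phi)+E(\psi)\ge4+2\sum_{m\ge5}\big(\|\phi_m\|_2^2+\|\psi_m\|_2^2\big).
$$
If the infimum of the left side were $4$, a minimizing sequence would subconverge in $L^2$ to two polynomials of degree at most three. They would have norm one and product zero on $S^+$. This is impossible, so (\ref{gap}) holds for some $\gamma>0$.

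Let $N_h(r)=\|h(r\,\cdot)\|_2$ and $\phi=h(r\,\cdot)|_{S^+}$. Comparison with the harmonic extension gives $N_h(\rho r)^2\le\sum\rho^{2m}\|\phi_m\|_2^2$ for $\rho\le1$, with equality at $\rho=1$. So the locally Lipschitz function $N_h$ is non-decreasing, and $rN_h'/N_h\ge E(\phi/\|\phi\|_2)$ almost everywhere on $\{N_h>0\}$. The same holds for $k$. By (\ref{gap}), $r^{-4-2\gamma}N_hN_k$ is non-decreasing.
\end{proof}

\subsection{Growth and homogeneity}

Let $\BB$ be the set of all limits of $u_r$ along sequences $r\to0$.

\begin{lemma}\label{blowups}
Let $u$ satisfy (\ref{pert}) and (\ref{cond}). Then $\|u_r\|_\infty$ is bounded for $r\le\frac12$. The set $\BB$ is a non-empty, compact and connected subset of $\HH(q)$, and each $\ell_j$ is constant on it.
\end{lemma}

\begin{proof}
Lemmas \ref{approx} and \ref{refl}(a) give $\ell_j(u_{\rho r})\le\ell_j(u_r)+C\omega(r)$ for $\frac12\le\rho\le1$. By iteration and the Dini condition, $\ell_j(u_r)$ has a finite limit as $r\to0$.

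Suppose that $m(r)=\|u_r\|_\infty$ is unbounded. Choose $r_k\to0$ with $m(r_k)=\max_{[r_k,1/2]}m\to\infty$. The functions $u_{r_k}/m(r_k)$ are bounded by $R^2$ in $B_R^+$ for $1\le R\le1/(2r_k)$, and their Laplacians and traces tend to zero. So they subconverge in $C^1_{loc}(\overline{\R^n_+})$ to a harmonic function $h$ of at most quadratic growth, with $h|_\Pi=0$, $\nabla h(0)=0$ and $\|h\|_\infty=1$. Thus $h=x_1\,b\cdot x'$ with $b\ne0$. But $\ell_j(h)=\lim\ell_j(u_{r_k})/m(r_k)=0$ for all $j$, a contradiction.

Hence $r\mapsto u_r$ is a continuous curve with precompact range in $C^1(\overline{B_1^+})$. Its limit set is non-empty, compact and connected.

For homogeneity we use Weiss' functional \cite{W1}, $\Phi(r)=J(u_r)-2\|u_r\|_2^2$, where $J$ is taken over $B_1^+$. Let $z=x\cdot\nabla u_r-2u_r$. Integration by parts gives
$$
r\Phi'(r)=2\|z\|_2^2-2\int_{B_1^+}z\,g(r\,\cdot)-2\int_{B_1\cap\Pi}z\,D_1u_r\ge2\|z\|_2^2-C\omega(r),
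$$
because $|z|\le C\omega(r)$ on $\Pi$. Since $\Phi$ is bounded,
$$
\int_{B_{1/2}^+}(x\cdot\nabla u-2u)^2|x|^{-n-4}\,dx<\infty .
$$
This integral is scale invariant, so all blow-ups are homogeneous of degree two.
\end{proof}

\section{Global solutions}

In this section we study $\HH(q)$. By \cite[Section 4]{AMM},
\begin{equation}\label{H0}
\HH(0)=\big\{0,\ \tfrac{\lambda_+}2x_1^2,\ -\tfrac{\lambda_-}2x_1^2\big\}.
\end{equation}
Note also that an element of $\HH(q)$ with constant Laplacian is a polynomial. To see this, subtract $q+cx_1^2$ with a suitable $c$ and reflect oddly.

\begin{lemma}\label{order}
Let $q$ be arbitrary. If $v\in\HH(q)$ is not a polynomial, then $R_jv=v$ for all $j$, and so $v$ is even. If $v,w\in\HH(q)$ are even, then $v\le w$ or $w\le v$.
\end{lemma}

\begin{proof}
Since $v_r=v$, Lemma \ref{refl}(a) shows that $|v-R_jv|$ is harmonic in $W_j$. By (\ref{kato}), $\beta(v)=\beta(R_jv)$ almost everywhere. If $v\ne R_jv$, then, say, $v>R_jv$ throughout $W_j$. The open sets $\{v>0\}$ and $\{R_jv<0\}$ then cover $W_j$ and are disjoint, so one of them contains $W_j$. Thus $\beta(v)=\beta(R_jv)$ is constant in $W_j$. Hence $\Delta v$ is constant in $\R^n_+$, and $v$ is a polynomial.

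The last assertion follows from Lemma \ref{product}, applied to the homogeneous functions $(v-w)^\pm$.
\end{proof}

To produce members of our explicit families with prescribed data we use Browder's theorem \cite{B}. It states that if $\Theta\subset\R^m$ is compact and convex and $F:[0,T]\times\Theta\to\Theta$ is continuous, then $\{(\tau,\theta):F(\tau,\theta)=\theta\}$ has a connected subset which meets both $\{\tau=0\}$ and $\{\tau=T\}$.

\begin{lemma}\label{browder}
Let $b_j\ge0$ be numbers, not all zero, and let $J_j$ be positive continuous functions on $\{\kappa\in[0,\infty)^{n-1}:|\kappa|\le T\}$. There is a connected set, containing $0$ and a point with $|\kappa|=T$, on which $(\kappa_jJ_j(\kappa))_j$ is a multiple of $(b_j)_j$.
\end{lemma}

\begin{proof}
Apply Browder's theorem on the simplex $\{\theta_j\ge0,\ \sum\theta_j=1\}$ to
$$
F_j(\tau,\theta)=\frac{b_j/J_j(\tau\theta)}{\sum_ib_i/J_i(\tau\theta)},
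$$
and put $\kappa=\tau\theta$.
\end{proof}

\begin{prop}\label{negative}
If $q\ge0$, then exactly one element of $\HH(q)$ takes negative values, and it is of the form $V_\kappa$.
\end{prop}

\begin{proof}
By (\ref{H0}) we may assume $q\ne0$. The trace of $V_\kappa$ is $\sum\kappa_jJ_jx_j^2$, where
$$
J_j=(\lambda_++\lambda_-)I_j+\frac{\lambda_-}{2(1-|\kappa|)} .
$$
Take $b_j=a_j$ and $T<1$ in Lemma \ref{browder}. On the resulting connected set the trace is a multiple of $q$. The factor is $0$ at $\kappa=0$, and it exceeds $1$ at $|\kappa|=T$ if $T$ is close to $1$. So some $V_\kappa$ belongs to $\HH(q)$.

Now let $v,w\in\HH(q)$ both take negative values. They change sign, so they are not polynomials. By Lemma \ref{order} they are even and, say, $h=w-v\ge0$. This function is harmonic in $\Omega_w^-$. On $S^+$ we have $Lw^-\ge\lambda_-\chi_{\{w<0\}}$ by (\ref{kato}), and both $w^-$ and $h$ vanish on $\Pi$. Hence
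$$
\lambda_-\int_{S^+\cap\Omega_w^-}h\le\langle Lw^-,h\rangle=\int_{S^+}w^-Lh=0 .
$$
So $hw^-=0$, and Lemma \ref{product} gives $h=0$.
\end{proof}

We turn to non-negative solutions, and normalize $\lambda_+=1$. Fix $p=\sum p_jx_j^2\ge0$ with $\Delta p=1$. Let $\cS$ be the set of all even non-negative elements of $\bigcup_{t\ge0}\HH(tp)$, with the metric of $\|\cdot\|_\infty$. For $v\in\cS$, define $t(v)$ by $v|_\Pi=t(v)p$, and write $\Omega_v=\Omega_v^+$. The non-zero polynomials in $\cS$ are
$$
P_t=tp+\tfrac{1-t}2x_1^2,\qquad0\le t\le1 .
$$
We shall see that $\cS$ is a folded curve, as in the problem of Ambrosetti and Prodi \cite{AP}.

\begin{lemma}\label{strict}
Let $v,w\in\cS$ satisfy $v\le w$ and $v\ne w$.

{\rm(a)} We have $v<w$ in $\Omega_v$.

{\rm(b)} If $v_k\to v$ and $w_k\to w$ in $\cS$, and $t(v_k)\le t(w_k)$, then $v_k\le w_k$ for large $k$.

Moreover, the function $t$ takes each value at most twice on $\cS$.
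\end{lemma}

\begin{proof}
(a) Let $O$ be a component of $\Omega_v$, and let $O^*$ be its image under $x'\mapsto-x'$. We claim that $\Omega_v=O\cup O^*$. Since $v=|\nabla v|=0$ on $\partial O\cap\R^n_+$, the function $v\chi_O$ is a homogeneous solution. If its trace is zero, then $O=\R^n_+$ by (\ref{H0}). Otherwise $O$ is adjacent to a whole component of $\{p>0\}\subset\Pi$, and no other component of $\Omega_v$ is adjacent to it. The set $\{p>0\}$ is either connected or has two opposite components. This proves the claim, which of course applies to $w$ as well.

The function $w-v$ is non-negative and harmonic in $O$. If it vanishes at a point of $O$, it vanishes in $O$, and then $O$ is also a component of $\Omega_w$. By the claim and evenness $v=w$, a contradiction.

(b) Extended by zero, $z_k=(v_k-w_k)^+$ is subharmonic and homogeneous in $\R^n$. If $z_k\not\equiv0$, the mean value inequality at a maximum point of $z_k|_{S^+}$ gives $|\{z_k>0\}\cap B_2|\ge\frac14|B_1|$. On the other hand, $\chi_{\{z_k>0\}}\to0$ almost everywhere. Indeed, this holds in $\Omega_v$ by (a), and in the interior of $\{v=0\}$ by (\ref{nondeg}), while $|\Gamma_v|=0$. So $z_k\equiv0$ for large $k$.

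Finally, suppose that three distinct elements have the same trace. By Lemma \ref{order} we can label them so that $v_1\le v_2\le v_3$. Put $\phi=v_2-v_1$ and $\psi=v_3-v_2$. Then $\psi$ is positive and harmonic in $\Omega_{v_2}$, and $\phi$ vanishes outside this set. Therefore
$$
\int_{S^+\cap(\Omega_{v_2}\setminus\Omega_{v_1})}\psi=\int_{S^+}\psi L\phi=\int_{S^+}\phi L\psi=0 .
$$
So $\Omega_{v_2}\setminus\Omega_{v_1}$ is a null set, and $\phi$ is harmonic. Thus $\phi=x_1\,b\cdot x'$. Since $\phi$ is even, $\phi=0$, a contradiction.
\end{proof}

\begin{prop}\label{arc}
The space $\cS$ is an arc with endpoints $0$ and $P_0$. Each of its elements is of the form $P_t$ or $U_\kappa$. The number $t_*=\max_{\cS}t$ equals $1$ if $p$ has rank one, and exceeds $1$ otherwise.
\end{prop}

\begin{proof}
\emph{Step 1. Explicit solutions connect $0$ to $P_0$.}
Let $\mathcal E$ consist of all $P_t$ and of those $U_\kappa$ which lie in $\cS$. By (\ref{Ibound}) this set is precompact. As $|\kappa|\to\infty$, the measure of $\{Q_\kappa\le0\}\cap B_1$ tends to zero. So any corresponding limit of functions $U_\kappa\in\cS$ has Laplacian $1$, is even, and vanishes at $e_1$. Hence
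\begin{equation}\label{limit}
U_\kappa\to P_1\qquad\text{as }|\kappa|\to\infty,\ U_\kappa\in\cS .
\end{equation}
In particular, $\mathcal E$ is compact. Let $\mathcal C$ be its component containing $U_0=0$. By Lemma \ref{browder} with $J_j=I_j$ and $b_j=p_j$, it contains functions $U_\kappa$ with arbitrarily large $|\kappa|$. So it contains $P_1$, and with it all $P_t$.

\emph{Step 2. Each $v\in\cS$ with $t(v)>0$ separates $0$ from $P_0$.}
We cover $\cS\setminus\{v\}$ by the two relatively closed sets $X_-=\{t\le t(v)\}$ and $X_+=\{t\ge t(v)\}$. Define
$$
\iota(w)=\begin{cases}0,&w\le v,\\ 1,&\text{otherwise}\end{cases}\quad\text{on }X_-,\qquad
\iota(w)=\begin{cases}1,&w\ge v,\\ 0,&\text{otherwise}\end{cases}\quad\text{on }X_+ .
$$
By Lemma \ref{order} the two definitions agree on $X_-\cap X_+$. The inequalities involved are closed conditions, and by Lemma \ref{strict}(b) they are also open in $X_-$ and $X_+$ respectively. So $\iota$ is continuous on $\cS\setminus\{v\}$.

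Clearly $\iota(0)=0$. If $P_0\le v$, then $\Delta v=1$, so $v=P_{t(v)}$ and $v(e_1)<P_0(e_1)$, which is absurd. Hence $\iota(P_0)=1$.

By Step 1, the connected set $\mathcal C$ must therefore contain $v$. In view of (\ref{H0}) we get $\cS=\mathcal C$. Thus $\cS$ is a compact connected metric space which is disconnected by the removal of any point other than $0$ and $P_0$. Such a space is an arc with these endpoints \cite[Theorems 6.6 and 6.17]{N}.

\emph{Step 3. The value of $t_*$.}
Let $k$ be the rank of $p$. If $U_\kappa\in\cS$, then $\kappa_j=0$ whenever $p_j=0$. For $k=1$, (\ref{Ibound}) gives $t(U_\kappa)<1$, so $t_*=1$.

Let $k\ge2$, and let $|\kappa|\to\infty$ with $U_\kappa\in\cS$. Then $I_j\to0$, and $\kappa_jI_j\to p_j$ by (\ref{limit}). So $\kappa_j\to\infty$ whenever $p_j>0$. From $t(U_\kappa)=2\sum\kappa_jI_j=\frac12\int_0^1A'A^{-3/2}(1-s)^{-1/2}ds$ we get
$$
\sqrt{A(1)}\,\big(t(U_\kappa)-1\big)=\frac12\int_0^1\frac{A'}{A}\sqrt{\frac{A(1)}{A}}\Big(\frac1{\sqrt{1-s}}-1\Big)ds-1 .
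$$
The integrand is non-negative, and its pointwise limit is at least $\frac k2s^{-k/2}$. By Fatou's lemma the right side tends to $+\infty$. Hence $t_*>1$.
\end{proof}

For indefinite $q$ we have not excluded that $\HH(q)$ contains an ordered arc. The next lemma shows that a solution cannot drift along such an arc. It replaces the linearization in the convergence arguments of \cite{AA} and \cite{HR}, which is not available for the discontinuous function $\beta$.

Put $\sigma(v)=\int_{S^+}v\,x_1$. Let $I$ be a compact interval, and let $w^s$, $s\in I$, be even elements of $\HH(q)$ with $\sigma(w^s)=s$. By Lemma \ref{order}, $w^s$ increases with $s$, and so $\|w^s-w^{s'}\|_1=|s-s'|$. If $\sigma(v)\in I$, put
$$
d(v)=\|v-w^{\sigma(v)}\|_1 .
$$
Both $\sigma$ and $d$ are Lipschitz with respect to $\|\cdot\|_1$.

\begin{lemma}\label{drift}
There is $C_0=C_0(n)$ with the following property. Let $v$ be an even $q$-solution with $\sigma(v)\in I$ and $\operatorname{dist}(\sigma(v),\partial I)\ge C_0d(v)$. Then for all $i\ge0$
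$$
|\sigma(v_{2^{-i}})-\sigma(v)|\le C_0d(v),\qquad d(v_{2^{-i}})\le C_02^{-\gamma i}d(v).
$$
\end{lemma}

\begin{proof}
Let $s_i=\sigma(v_{2^{-i}})$. Suppose that $s_i\in I$, and put $d_i=d(v_{2^{-i}})$ and $h=v-w^{s_i}$. By (\ref{poisson}), applied to $|h_{2^{-i}}|$,
\begin{equation}\label{step}
|s_{i+1}-s_i|=|\sigma(h_{2^{-i-1}})|\le Cd_i .
\end{equation}
Since $\sigma(h_{2^{-i}})=0$, both numbers $\|h^\pm_{2^{-i}}\|_1$ equal $d_i/2$. Since $w^{s_i}$ and $w^{s_0}$ are ordered, one of the numbers $\|h^\pm\|_1$ is at most $d_0$, and the other is at most $d_0+|s_i-s_0|$. For $i\ge1$ we apply Lemma \ref{product} to $h^\pm_{1/2}$ and then use (\ref{poisson}). This gives
\begin{equation}\label{decay}
d_i^2\le C2^{-2\gamma i}\|h^+\|_1\|h^-\|_1\le C2^{-2\gamma i}d_0\big(d_0+|s_i-s_0|\big).
\end{equation}
The same is trivially true for $i=0$.

Let $M_m=d_0+\max_{i\le m}|s_i-s_0|$. If $s_0,\dots,s_{m-1}\in I$, then (\ref{step}) and (\ref{decay}) give $M_m\le d_0+C\sqrt{d_0M_m}$. So $M_m\le C_1(n)d_0$, and $s_m\in I$ provided $C_0\ge C_1$. The first estimate follows by induction, and the second from (\ref{decay}).
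\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{blowups} we must show that the connected set $\BB$ is a single point. The convergence of the phases then follows from (\ref{nondeg}).

Suppose that some $\ell_j$ is non-zero on $\BB$. By Lemma \ref{order}, all blow-ups are polynomials $q+x_1\,b\cdot x'+cx_1^2$. The values of $\ell_2,\dots,\ell_n$ determine $|b_2|,\dots,|b_n|$, and the equation leaves finitely many values for $c$. So $\BB$ is finite, and hence a point.

Now let all $\ell_j$ vanish on $\BB$, so that all blow-ups are even. If $q$ is semidefinite, then $\BB$ is finite by Proposition \ref{negative} and Lemma \ref{strict}. So let $q$ change sign. By Lemma \ref{order}, $\sigma$ is injective on $\BB$. Thus $\BB=\{w^s:s\in I\}$ for a compact interval $I$, as in Lemma \ref{drift}. Assume that $I$ has positive length.

Lemmas \ref{approx} and \ref{refl}(b),(c) give
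$$
\ell_j(u_{r/2})\le\vartheta\ell_j(u_r)+C\omega(r),\qquad
\|u_{r/2}-R_ju_{r/2}\|_\infty\le C\big(\ell_j(u_r)+\omega(r)\big).
$$
By the Dini condition, $\|u_r-u_r^*\|_\infty$ is summable over $r=2^{-i}$. Fix $N$ with $C_02^{-\gamma N}\le\frac12$, and put $u^{(k)}=u_{2^{-Nk}}$. By Lemma \ref{approx}, $u^{(k)}$ is within $\epsilon_k$ of an even $q$-solution, where $\sum\epsilon_k<\infty$.

Let $\sigma_k=\sigma(u^{(k)})$, and let $\delta_k=d(u^{(k)})$ when $\sigma_k\in I$. Since $u^{(k)}$ approaches $\BB$, these numbers $\delta_k$ tend to zero. If $k$ is large and $\sigma_k$ lies in the middle half $I'$ of $I$, then Lemma \ref{drift} applies to the approximating solution. With $i=N$ it gives
$$
|\sigma_{k+1}-\sigma_k|\le C(\delta_k+\epsilon_k),\qquad\delta_{k+1}\le\tfrac12\delta_k+C\epsilon_k .
$$
Hence, if $k$ is large and $\sigma_k,\dots,\sigma_m\in I'$,
\begin{equation}\label{trap}
|\sigma_{m+1}-\sigma_k|\le C\Big(\delta_k+\sum_{i\ge k}\epsilon_i\Big).
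\end{equation}

Blow-ups are homogeneous, so each of them is the limit of a subsequence of $u^{(k)}$. We can thus choose $k$ such that $\sigma_k$ is as close to the midpoint of $I$, and the right side of (\ref{trap}) is as small, as we wish. By induction $\sigma_m\in I'$ for all $m\ge k$. But the endpoints of $I$ are limit points of $(\sigma_m)$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem B]
The listed functions are solutions by Section \ref{examples}. Conversely, Proposition \ref{negative} covers the elements which take negative values. A non-negative element which is not of type (i) is even by Lemma \ref{order}, and so it is of type (ii) by Proposition \ref{arc}.

On the arc $\cS$ the continuous function $t\ge0$ vanishes at both ends, and by Lemma \ref{strict} it takes each value at most twice. So it increases strictly to $t_*$ and then decreases strictly. This gives the count. Elements with the same trace are ordered by Lemma \ref{order}. The polynomial $P_t$ is positive almost everywhere, while $U_\kappa$ vanishes on an open set, so $P_t$ is the larger one. The statement on $t_*$ is part of Proposition \ref{arc}.
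\end{proof}

\begin{proof}[Proof of Theorem C]
Let $r$ be small. On a given compact subset of $\R^n_+\cap\{Q_\kappa>0\}$ we have $u_r>0$. On a given compact subset of $\R^n_+\cap\{Q_\kappa<0\}$ we have $u_r<0$ if $u_0=V_\kappa$, and $u_r=0$ by (\ref{nondeg}) if $u_0=\lambda_+U_\kappa$. This gives the convergence of $r^{-1}\Gamma_u$.

(a) Consider a closed half-annulus centred at $0$. Near its flat part $u_0>0$, and so $u_r>0$ there. If $u_0=V_\kappa$, then $D_1u_0<0$ on the cone, and the implicit function theorem applies to $u_r$. If $u_0=\lambda_+U_\kappa$, then (\ref{nondeg}) shows that $u_r\ge0$ in the half-annulus, and Lemma \ref{caff} applies. In both cases $\Gamma_{u_r}$ is there a graph over $\Pi$, which converges in $C^1$ to the cone. Scaling back, we get $|e(x')|/|x'|+|\nabla e(x')|\to0$ as $x'\to0$.

(b) We normalize $\lambda_+=1$ and write $U=U_\kappa$. Let $\overline U\ge U$ be the other even non-negative element of $\HH(q)$.

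\emph{Step 1. There are $\eta>0$ and $\rho\in(0,\frac14)$ such that
\begin{equation}\label{contr}
\|v_\rho-w_\rho\|_\infty\le\tfrac12\|v-w\|_\infty
\end{equation}
for all non-negative solutions $v,w\in C(\overline{B_1^+})$ which agree on $\Pi$ and are within $\eta$ of $U$.}

The function $\psi=\overline U-U\ge0$ is of class $C^1$, and by Lemma \ref{strict}(a) it is positive and harmonic in $\Omega_U$. By Hopf's lemma it is also positive on $\Gamma_U$. Let $\Omega^\epsilon=\{x\in\R^n_+:Q_\kappa>-\epsilon|x|^2\}$. We claim that for some $\epsilon>0$ the first Dirichlet eigenvalue of $\Omega^\epsilon\cap S^+$ exceeds $2n$.

Otherwise the normalized non-negative first eigenfunctions, extended by zero, subconverge weakly in $W_0^{1,2}(S^+)$ as $\epsilon\to0$. The limit $\phi\ne0$ vanishes outside $\Omega_U$, and $L\phi$ is a non-negative measure on $S^+$, supported in $\overline{\Omega_U}$. Since $\langle L\phi,\psi\rangle=\int\phi L\psi=0$, this measure is zero. So $\phi$ is analytic in $S^+$ and vanishes on an open set, a contradiction.

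Fix such an $\epsilon$, and write the eigenvalue as $\alpha(\alpha+n-2)$ with $\alpha>2$. Let $h=|v-w|$ and $\delta>0$. If $\eta$ is small, (\ref{nondeg}) gives $h=0$ in $B_{1/2}^+\setminus(\Omega^\epsilon\cup B_\delta)$. By (\ref{poisson}), the subharmonic function $(h-C\delta\|h\|_\infty)^+$ then vanishes in $B_{1/2}^+\setminus\Omega^\epsilon$. The Phragm\'en--Lindel\"of estimate in the cone $\Omega^\epsilon$ gives
$$
h\le C(\rho^\alpha+\delta)\|h\|_\infty\quad\text{in }B_\rho^+ ,
$$
with $C$ independent of $\rho$ and $\delta$. We obtain (\ref{contr}) by choosing first $\rho$, then $\delta$, and then $\eta$.

\emph{Step 2. Nearby centres.}
Let $\zeta\in\Pi$ be in the range of $\pi$. If $a_j>0$, then $D_jf(\zeta)=0$. If $a_j=0$, fix $\epsilon>0$. Near $0$ we have $|D_{jj}f|\le\epsilon$, so $0\le f(\zeta)+sD_jf(\zeta)+\epsilon s^2/2$ for small $\zeta$ and $s$. Taking $s=-D_jf(\zeta)/\epsilon$ gives $|D_jf(\zeta)|^2\le2\epsilon f(\zeta)$. Hence the trace $f_r^\zeta$ of $u_r^\zeta(x):=u(\zeta+rx)/r^2$ satisfies
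\begin{equation}\label{trace}
f_r^\zeta(x')=q(x')+\frac{f(\zeta)}{r^2}+o(1)\Big(|x'|^2+\frac{f(\zeta)}{r^2}\Big)\quad\text{as }|\zeta|+r|x'|\to0 .
\end{equation}

Let $\eta'=\rho^2\eta/8$. Suppose that $\|u_r^\zeta-U\|_\infty\le\eta/2$ and that $|f_r^\zeta-q|\le\eta'$ on $B_1\cap\Pi$. The non-negative $q$-solution with boundary values $(u_r^\zeta-f_r^\zeta+q)^+$ is within $\eta'$ of $u_r^\zeta$. Applying (\ref{contr}) to this solution and $U$, we get
$$
\|u_{\rho r}^\zeta-U\|_\infty\le\tfrac12\big(\tfrac\eta2+\eta'\big)+\rho^{-2}\eta'\le\tfrac\eta2 .
$$
Choose $r_0$ small, with $\|u_{r_0}-U\|_\infty\le\eta/4$, and $M$ large. By (\ref{trace}) and induction, for all such $\zeta$ near $0$,
\begin{equation}\label{close}
\|u_r^\zeta-U\|_\infty\le\eta/2\qquad\text{whenever }r=\rho^ir_0\ge M\sqrt{f(\zeta)},\ i\ge0.
\end{equation}

\emph{Step 3. If $\zeta_k\to0$ in the range of $\pi$, $r_k\to0$ and $f(\zeta_k)/r_k^2\to cI_0$, then $u_{r_k}^{\zeta_k}\to U_{\kappa,c}$ locally uniformly in $\overline{\R^n_+}$.}

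By (\ref{close}) and (\ref{trace}), every subsequence has a further subsequence converging to a solution $v\ge0$ in $\R^n_+$ with trace $q+cI_0$. Moreover, there is $R_0$ such that $\|v_R-U\|_\infty\le\eta$ for $R=R_0\rho^{-i}$ and all large $i$. The function $U_{\kappa,c}$ has the same properties, because $(U_{\kappa,c})_R=U_{\kappa,c/R^2}$. By (\ref{contr}), the bounded sequence $\|(v-U_{\kappa,c})_{R_0\rho^{-i}}\|_\infty$ at least doubles at each step from some index on. So it vanishes, and $v=U_{\kappa,c}$.

\emph{Step 4. The graph.}
Let $\Psi(x')=\sum\kappa_j(x_j-\pi_j(x'))^2+f(\pi(x'))/I_0$. Take any sequence of points $x\to0$ in $\R^n_+$. We apply Step 3, along a subsequence, with $\zeta=\pi(x')$ and $r^2=x_1^2+\Psi(x')$. The points $(x-\zeta)/r$ are bounded, and their limit $\hat x$ satisfies
$$
Q_\kappa(\hat x)+c=\lim\frac{\Psi(x')-x_1^2}{\Psi(x')+x_1^2}.
$$
Together with (\ref{nondeg}), this shows the following for each $\delta>0$ and all $x$ close enough to $0$. If $x_1^2\le(1-\delta)\Psi(x')$, then $u(x)>0$. If $x_1^2\ge(1+\delta)\Psi(x')$, then $u$ vanishes near $x$.

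If the points $x$ lie on $\Gamma_u$, then $\hat x$ lies on $\{Q_\kappa+c=0\}$ and $\hat x_1^2=\frac12$. Near $\hat x$ this quadric is a smooth graph of slope at most $\max\sqrt{\kappa_j}$. By Lemma \ref{caff}, near each of its points close to $0$ the free boundary $\Gamma_u$ is therefore a $C^1$ graph of slope at most $1+\max\sqrt{\kappa_j}$, with $\Omega_u^+$ below it.

So, near the origin, the normal line over $x'$ meets $\Gamma_u$ exactly once if $\Psi(x')>0$, at a height $\varphi(x')$. If $\Psi(x')=0$, then $u$ vanishes on this line, and we put $\varphi(x')=0$. We have shown that $\varphi^2=(1+o(1))\Psi$. The function $\varphi$ is continuous, and it is of class $C^1$ with bounded gradient on $\{\varphi>0\}$. Hence it is Lipschitz.
\end{proof}

\begin{thebibliography}{AMM}

\bibitem[AA]{AA} W. K. Allard, F. J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

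\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli, A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. 282 (1984), 431--461.

\bibitem[AP]{AP} A. Ambrosetti, G. Prodi, \emph{On the inversion of some differentiable mappings with singularities between Banach spaces}, Ann. Mat. Pura Appl. 93 (1972), 231--246.

\bibitem[A]{A} J. Andersson, \emph{On the regularity of a free boundary near contact points with a fixed boundary}, J. Differential Equations 232 (2007), 285--302.

\bibitem[AMM]{AMM} J. Andersson, N. Matevosyan, H. Mikayelyan, \emph{On the tangential touch between the free and the fixed boundaries for the two-phase obstacle-like problem}, Ark. Mat. 44 (2006), 1--15; arXiv:math/0405562.

\bibitem[AM]{AM} J. Andersson, H. Mikayelyan, \emph{On the non-tangential touch between the free and the fixed boundaries for the two-phase obstacle-like problem}, Math. Ann. 352 (2012), 357--372.

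\bibitem[AS]{AS} J. Andersson, H. Shahgholian, \emph{Global solutions of the obstacle problem in half-spaces, and their impact on local stability}, Calc. Var. Partial Differential Equations 23 (2005), 271--279.

\bibitem[B]{B} F. E. Browder, \emph{On continuity of fixed points under deformations of continuous mappings}, Summa Brasil. Math. 4 (1960), 183--191.

\bibitem[C]{C} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[EFW]{EFW} S. Eberle, A. Figalli, G. S. Weiss, \emph{Complete classification of global solutions to the obstacle problem}, Ann. of Math. 201 (2025); arXiv:2208.03108.

\bibitem[HR]{HR} J. K. Hale, G. Raugel, \emph{Convergence in gradient-like systems with applications to PDE}, Z. Angew. Math. Phys. 43 (1992), 63--124.

\bibitem[HH]{HH} H. Han, G. Huang, \emph{Regularity of free boundary for Monge--Amp\`ere obstacle problem up to the boundary}, arXiv:2610.08351.

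\bibitem[I]{I} E. Indrei, \emph{Boundary regularity and non-transversal intersection for the fully nonlinear obstacle problem}, Comm. Pure Appl. Math. 72 (2019), 1459--1473.

\bibitem[IT]{IT} I. Izmestiev, S. Tabachnikov, \emph{Ivory's theorem revisited}, arXiv:1610.01384.

\bibitem[N]{N} S. B. Nadler, \emph{Continuum Theory. An Introduction}, Marcel Dekker, 1992.

\bibitem[PSU]{PSU} A. Petrosyan, H. Shahgholian, N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.

\bibitem[SU]{SU} H. Shahgholian, N. Uraltseva, \emph{Regularity properties of a free boundary near contact points with the fixed boundary}, Duke Math. J. 116 (2003), 1--34.

\bibitem[SUW]{SUW} H. Shahgholian, N. Uraltseva, G. S. Weiss, \emph{The two-phase membrane problem---regularity of the free boundaries in higher dimensions}, Int. Math. Res. Not. (2007), rnm026.

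\bibitem[SW]{SW} H. Shahgholian, G. S. Weiss, \emph{The two-phase membrane problem---an intersection-comparison approach to the regularity at branch points}, Adv. Math. 205 (2006), 487--503.

\bibitem[U]{U} N. N. Uraltseva, \emph{Two-phase obstacle problem}, J. Math. Sci. 106 (2001), 3073--3077.

\bibitem[W1]{W1} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999), 23--50.

\bibitem[W2]{W2} G. S. Weiss, \emph{An obstacle-problem-like equation with two phases: pointwise regularity of the solution and an estimate of the Hausdorff dimension of the free boundary}, Interfaces Free Bound. 3 (2001), 121--128.

\end{thebibliography}

\end{document}
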